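# The Tits alternative for Garside groups, and subgroups of periodic elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee and Lee proved that finite subgroups of the central quotient $G_\Delta$ of a Garside group $G$ are cyclic. We extend this to a theorem on arbitrary subgroups: every subgroup of $G$ either contains a free group of rank two or embeds in $\mathbb Z^d\rtimes S_d$, where $d=\|\Delta\|$. Every subgroup consisting of periodic elements is cyclic. Thus $G$ and $G_\Delta$ satisfy the strong Tits alternative, and every torsion subgroup of $G_\Delta$ is finite cyclic. The proof allows infinitely many simple elements, so it also gives the Tits alternative for all Euclidean Artin groups.

## 1. Introduction

### Conventions

A *Garside monoid* $G^+$ is a cancellative monoid with the following properties.

- For each $a$, the supremum $\|a\|$ of the number of factors in a factorization of $a$ into nontrivial elements is finite.
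- Left and right divisibility are lattice orders.
- There is an element $\Delta\ne1$ whose left and right divisors coincide and generate $G^+$.

Its group of fractions $G$ is a *Garside group*. It has *finite type* if $\Delta$ has finitely many divisors, as is assumed in [LL], and *infinite type* otherwise. Write $x\le y$ if $x^{-1}y\in G^+$, and put

$$\sup g=\min\{k\in\mathbb Z: g\le\Delta^k\},\qquad \operatorname{len}g=\sup g+\sup g^{-1}.$$

This is the usual canonical length. An element is *periodic* if one of its nonzero powers is a power of $\Delta$. In finite type, $\Delta^m$ denotes the least positive central power of $\Delta$, and $G_\Delta=G/\langle\Delta^m\rangle$.

We write $\mathbb Z\wr S_r=\mathbb Z^r\rtimes S_r$, and $|w|$ for word length with respect to a basis of a free group.

### Previous results

Bestvina [Bv] proved that finite subgroups of $G_\Delta$ are cyclic when $G$ is a spherical Artin group. For Garside groups of finite type, Charney, Meier and Whittlesey [CMW] proved that they are abelian of rank at most two. Lee and Lee proved that *abelian* subgroups of $G$ consisting of periodic elements are cyclic. They deduced that *finite* subgroups of $G_\Delta$ are cyclic [LL, Lemma 3.16 and Theorem 3.17]. This is the theorem we improve.

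For other subgroups, the best results known to us are the following.

- Garside groups of finite type are Helly groups (Huang–Osajda [HuO]). Their solvable subgroups are finitely generated and virtually abelian; see [CMW] and, for all Helly groups, Valiunas [V].
- Torsion subgroups are finite in Helly groups (Haettel–Osajda [HaO]) and in CAT(0) groups (Hou–Izeki–Ji–Karlsson–Wu [HIJKW]). These results do not cover $G_\Delta$ in general: the theorem of [HuO] concerns $G$, and $G_\Delta$ is not known to be CAT(0).
- The Tits alternative holds for spherical Artin groups, by linearity [T, CW, Di]. It also holds for Artin groups of type FC (Martin–Przytycki [MP]) and for two-dimensional Artin groups (Martin [M]). Linearity cannot settle the case of Garside groups, since some of them are not linear (Haettel–Huang [HH1]).

To our knowledge, neither the Tits alternative for Garside groups nor the finiteness of torsion subgroups of $G_\Delta$ was known.

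### New results

**Theorem A.** *Let $G$ be a Garside group of finite or infinite type, and let $d=\|\Delta\|$. Every subgroup $H\le G$ satisfies exactly one of the following.*

*(a) $H$ contains a free group $F$ of rank two with $\operatorname{len}w\ge|w|$ for all $w\in F$.*

*(b) $H$ embeds in $\mathbb Z\wr S_d$. In particular, $H$ has a normal subgroup of index at most $d!$ that is free abelian of rank at most $d$.*

*If every element of $H$ is periodic, then $H$ is cyclic.*

**Corollary B.** *Let $G$ have finite type.*

1. *Every torsion subgroup of $G_\Delta$ is finite cyclic, of order at most $md$.*
2. *Every subgroup of $G_\Delta$ either contains a free group of rank two that is undistorted in $G_\Delta$, or has a subgroup of index at most $d!$ that is finitely generated abelian of torsion-free rank at most $d-1$.*

**Corollary C.** *In each of the following groups, every subgroup either contains a nonabelian free group or is finitely generated and virtually abelian:*

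1. *all Artin groups of Euclidean type, including $\widetilde F_4,\widetilde E_6,\widetilde E_7,\widetilde E_8$;*
2. *all groups $\Gamma$ such that $\Gamma\times\mathbb Z$ is Garside, including the Artin groups of cyclic type of [HH2];*
3. *all weak Garside groups of finite type.*

These results follow from a theorem on actions. By a *Garside lattice of height at most $d$* (compare [HH1]) we mean a lattice $L$ with an automorphism, written $x\mapsto x+1$, such that for all $x,y\in L$:

- $x<x+1$;
- $y\le x+k$ for some $k\in\mathbb Z$;
- every chain $x_0<\dots<x_k$ in the interval $[x,x+1]$ has $k\le d$.

Groups act on $L$ by lattice automorphisms that commute with $x\mapsto x+1$. Put

$$\delta(x,y)=\min\{k\in\mathbb Z:y\le x+k\}.$$

**Theorem D.** *Let a countable group $H$ act on a Garside lattice $L$ of height at most $d$, and let $o\in L$. Then one of the following holds.*

*(a) $H$ contains a free group $F$ of rank two with $\delta(o,wo)+\delta(wo,o)\ge|w|$ for all $w\in F$.*

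*(b) There is a homomorphism $\rho:H\to\mathbb Z\wr S_r$, with $1\le r\le d$, such that every finitely generated subgroup of $\ker\rho$ fixes a point of $L$.*

*If $\delta(o,g^no)+\delta(g^no,o)$ grows sublinearly in $n$ for every $g\in H$, then (b) holds with $r=1$.*

### Method

The key observation is that the infinite matrix $(\sup(xy))_{x,y\in G}$ has tropical rank at most $\|\Delta\|$, in the sense of Develin–Santos–Sturmfels [DSS]. This bound lets us treat $\sup$ like the logarithm of the norm of a $d$-dimensional representation, although there may be no such representation.

Several steps adapt ideas from the theory of linear groups:

- ping-pong, as in Tits [T];
- Furstenberg's argument that stationary measures vanish on proper subspaces [F];
- the use of limit operators of minimal rank, as in Abels–Margulis–Soifer [AMS];
- the almost extremal norms of Rota–Strang [RS].

Apart from basic Garside theory, the proofs of Theorems A and D use only two outside results. Both are classical facts about weakly almost periodic functions, and they are stated in §3.1.

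## 2. Gauges of finite rank

A *gauge* on a group $H$ is a function $\ell:H\to\mathbb R$ with $\ell(1)=0$ and $\ell(xy)\le\ell(x)+\ell(y)$. It may be asymmetric and may take negative values. Put

$$\operatorname{len}_\ell g=\ell(g)+\ell(g^{-1})\ge0.$$

For a nonempty finite set $S\subset H$, let $S^n$ be the set of products of $n$ elements of $S$. By Fekete's lemma we may define

$$\lambda_\ell(S)=\lim_{n\to\infty}\frac1n\max_{w\in S^n}\ell(w)=\inf_{n\ge1}\frac1n\max_{w\in S^n}\ell(w).$$

This number is finite, since it is at least $-\ell(s^{-1})$ for any $s\in S$. We write $\lambda_\ell(g)=\lambda_\ell(\{g\})$, and we drop the subscript $\ell$ when it is clear. The function $g\mapsto\lambda(g)$ is conjugation invariant, and $\lambda(g^n)=n\lambda(g)$ for $n\ge1$.

A real square matrix $(a_{ij})$ is *dominant* if

$$\sum_i a_{ii}>\sum_i a_{i\sigma(i)}\qquad\text{for every permutation }\sigma\ne\mathrm{id}.$$

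Adding constants to rows or columns does not affect dominance. The *rank* $\operatorname{rk}\ell\ge1$ is the supremum of the sizes of dominant matrices of the form $(\ell(x_iy_j))$ with $x_i,y_j\in H$.

**Theorem E.** *Let $\ell$ be a gauge of finite rank $d$ on a countable group $H$. Then one of the following holds.*

*(a) $H$ contains a free group $F$ of rank two with $\operatorname{len}_\ell w\ge|w|$ for all $w\in F$.*

*(b) There are a finite-index subgroup $K\le H$ and homomorphisms $\chi_1,\dots,\chi_r:K\to\mathbb R$, with $1\le r\le d$, such that for every nonempty finite $S\subset K$,*

$$\lambda_\ell(S)=\max_{s\in S}\max_i\chi_i(s).$$

Until the end of §3, the group $H$, the gauge $\ell$ and the rank $d$ are as in Theorem E.

### Cancellation

Define

$$D(x,y)=\ell(x)+\ell(y)-\ell(xy).$$

Directly from the definitions,

$$0\le D(x,y)\le\min(\operatorname{len}x,\operatorname{len}y),\qquad D(x,x^{-1})=\operatorname{len}x,\tag{1}$$

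$$D(x,y)+D(xy,z)=D(x,yz)+D(y,z).\tag{2}$$

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Let $\widehat H=H^{\mathbb N}$ be the group of all sequences in $H$. It contains $H$ as the constant sequences. For $a,b\in\widehat H$ put

$$D(a,b)=\lim_\omega D(a_n,b_n)\in[0,\infty],\qquad \operatorname{len}a=\lim_\omega\operatorname{len}a_n\in[0,\infty].$$

Formulas (1) and (2) remain true on $\widehat H$. They imply that, for $h\in H$ and $a,b\in\widehat H$,

$$D(ha,b)\approx D(a,b),\qquad D(a,bh)\approx D(a,b),\qquad D(ah,b)\approx D(a,hb).\tag{3}$$

Here $\approx$ means that both sides are infinite, or that both are finite and differ by at most $\operatorname{len}h$.

**Lemma 2.1.** *Let $a_1,\dots,a_k,b_1,\dots,b_k\in\widehat H$. If $\sum_iD(a_i,b_i)<\sum_iD(a_i,b_{\sigma(i)})$ for every $\sigma\ne\mathrm{id}$, then $k\le d$.*

*Proof.* These finitely many strict inequalities hold simultaneously in some coordinate $n$. The terms involving $\ell$ of a single element cancel, and what remains says that $(\ell(a_{i,n}b_{j,n}))$ is dominant. ∎

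Call $\ell$ *reducible* if there are a finite-index subgroup $K\le H$ and $a,b\in\widehat H$ such that

$$D(ak,b)=\infty\quad\text{for all }k\in K.\tag{4}$$

Otherwise call $\ell$ *irreducible*.

## 3. Proof of Theorem E

### 3.1. The bounded case

We use two classical theorems about a discrete group $H$.

- **Grothendieck's criterion** [Gk]. A bounded function $f:H\to\mathbb R$ is weakly almost periodic if and only if $\lim_i\lim_jf(x_iy_j)=\lim_j\lim_if(x_iy_j)$ for all sequences for which both iterated limits exist.
- **Ryll-Nardzewski's theorem** (see [Gl, §3.1]). The space of weakly almost periodic functions on $H$ has a translation-invariant mean $\mathsf M$.

**Proposition 3.1.** *If $\operatorname{len}$ is bounded on $H$, then there is a homomorphism $\chi:H\to\mathbb R$ such that $\ell-\chi$ is bounded.*

*Proof.* By (1), $D$ is bounded. We first show that for any sequences $(x_i)$ and $(y_j)$ in $H$, the numbers

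$$A=\lim_{i\to\omega}\lim_{j\to\omega}D(x_i,y_j),\qquad B=\lim_{j\to\omega}\lim_{i\to\omega}D(x_i,y_j)$$

are equal. Suppose not. Put $k=d+1$ and $\varepsilon=|A-B|/(2k)$. The sets

$$I=\{i:|\lim_{j\to\omega}D(x_i,y_j)-A|<\varepsilon\},\qquad J=\{j:|\lim_{i\to\omega}D(x_i,y_j)-B|<\varepsilon\}$$

belong to $\omega$. We can therefore choose indices alternately from $I$ and $J$ so that $D(x_i,y_j)$ is at distance less than $\varepsilon$ from $A$ when $i$ was chosen before $j$, and from $B$ when $j$ was chosen before $i$. Use the order $i_1,j_1,\dots,i_k,j_k$ if $A<B$, and the order $j_1,i_1,\dots,j_k,i_k$ if $B<A$.

In the matrix $(D(x_{i_p},y_{j_q}))$, the entries on the diagonal and on one side of it are within $\varepsilon$ of $\min(A,B)$. The entries on the other side are within $\varepsilon$ of $\max(A,B)$. Every nonidentity permutation uses entries on both sides of the diagonal. Its sum thus exceeds $k\min(A,B)+k\varepsilon$, which in turn exceeds the diagonal sum. This contradicts Lemma 2.1, so $A=B$.

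For $g\in H$ put $\psi_g(y)=\ell(gy)-\ell(y)=\ell(g)-D(g,y)$. By (2),

$$\psi_g(xy)=\psi_g(x)+D(x,y)-D(gx,y).$$

Each term on the right is bounded and has equal iterated $\omega$-limits. Hence $\psi_g$ is weakly almost periodic.

Put $\chi(g)=\mathsf M(\psi_g)$. The identity $\psi_{gh}(y)=\psi_g(hy)+\psi_h(y)$ shows that $\chi$ is a homomorphism. Finally, $0\le\ell-\chi\le\sup D$. ∎

### 3.2. The reducible case

The next proposition plays the role of passing to a quotient representation and a subrepresentation.

**Proposition 3.2.** *Suppose that $K,a,b$ satisfy (4). Then there are gauges $\ell_1,\ell_2\le\ell$ on $K$ such that*

1. *$\operatorname{rk}\ell_1+\operatorname{rk}\ell_2\le d$;*
2. *$\lambda_\ell(S)=\max(\lambda_{\ell_1}(S),\lambda_{\ell_2}(S))$ for every nonempty finite $S\subset K$.*

*Proof.* Put

$$Z=aK,\qquad W=\{w\in\widehat H:D(z,w)=\infty\text{ for all }z\in Z\}.$$

Then $ZK=Z$ and $b\in W$. By (3), $KW=W$. For $g\in K$ and $z,w\in\widehat H$ define

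$$\alpha(z,g)=\ell(g)-D(z,g)=\lim_\omega\big(\ell(z_ng)-\ell(z_n)\big),$$

$$\beta(g,w)=\ell(g)-D(g,w)=\lim_\omega\big(\ell(gw_n)-\ell(w_n)\big).$$

Both numbers lie in $[-\ell(g^{-1}),\ell(g)]$, and

$$\alpha(z,gh)=\alpha(z,g)+\alpha(zg,h),\qquad\beta(gh,w)=\beta(g,hw)+\beta(h,w).$$

It follows that

$$\ell_1(g)=\sup_{z\in Z}\alpha(z,g),\qquad \ell_2(g)=\sup_{w\in W}\beta(g,w)$$

are gauges on $K$ that are bounded above by $\ell$.

*Proof of 1.* Let $(\ell_1(x_iy_j))$ be dominant of size $p$, with $x_i,y_j\in K$. Choose $z_i\in Z$ with $\alpha(z_i,x_iy_i)$ sufficiently close to $\ell_1(x_iy_i)$. Since $\alpha(z_i,x_iy_j)\le\ell_1(x_iy_j)$ for all $j$, the matrix

$$\alpha(z_i,x_iy_j)=\alpha(z_i,x_i)+\ell(y_j)-D(z_ix_i,y_j)$$

is still dominant. Hence $(-D(z_ix_i,y_j))$ is dominant.

In the same way, if $(\ell_2(x'_iy'_j))$ is dominant of size $q$, there are $w_j\in W$ such that

$$\beta(x'_iy'_j,w_j)=\ell(x'_i)+\beta(y'_j,w_j)-D(x'_i,y'_jw_j)$$

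is dominant. Hence $(-D(x'_i,y'_jw_j))$ is dominant.

Now form the matrix of values of $D$ whose rows and columns are indexed respectively by

$$(z_1x_1,\dots,z_px_p,x'_1,\dots,x'_q)\quad\text{and}\quad(y_1,\dots,y_p,y'_1w_1,\dots,y'_qw_q).$$

Its two diagonal blocks have finite entries. Its upper right block is identically $\infty$, because $z_ix_i\in Z$ and $y'_jw_j\in W$. A permutation with finite sum therefore preserves both blocks, so the identity is the unique permutation of least sum. Lemma 2.1 gives $p+q\le d$.

*Proof of 2.* Put $\lambda=\lambda_\ell(S)$. Clearly $\lambda_{\ell_1}(S)\le\lambda$ and $\lambda_{\ell_2}(S)\le\lambda$. Assume that $\lambda_{\ell_1}(S)<\lambda$, and fix $p\ge1$. It suffices to find $x\in S^p$ with $\ell_2(x)\ge p\lambda$.

Let $M_n$ be the maximum of $\ell$ on $S^n$. Since $M_n/n\to\lambda$, there are integers $n_j\to\infty$ with $M_{n_j+p}-M_{n_j}\ge p\lambda-1/j$. Choose $x_j\in S^p$ and $y_j\in S^{n_j}$ with $\ell(x_jy_j)=M_{n_j+p}$. After passing to a subsequence, $x_j=x$ is constant. Then

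$$\ell(xy_j)-\ell(y_j)\ge p\lambda-1/j.\tag{5}$$

We also have $\ell(y_j)\ge(n_j+p)\lambda-\ell(x)$, whereas $\limsup_j\ell_1(y_j)/n_j<\lambda$. After passing to a further subsequence, $\ell(y_j)-\ell_1(y_j)>j$. Consequently

$$D(z,y_j)>j\qquad\text{for all }z\in Z\text{ and all }j.$$

Enumerate the countable set $Z$ as $z^1,z^2,\dots$, allowing repetitions. Each set

$$N_j=\{n\ge j: D(z^i_n,y_j)>j\text{ for all }i\le j\}$$

belongs to $\omega$. Let $j(n)$ be the largest $j$ with $n\in N_j$, or $1$ if there is none. Define $w\in\widehat H$ by $w_n=y_{j(n)}$.

For $n\in N_j$ we have $j(n)\ge j$, and $D(z^i_n,w_n)>j$ for all $i\le j$. Thus $w\in W$ and $\lim_\omega j(n)=\infty$. By (5), $\ell_2(x)\ge\beta(x,w)\ge p\lambda$. ∎

### 3.3. General position in the irreducible case

**Proposition 3.3.** *Suppose that $\ell$ is irreducible. For any finitely many pairs $(a_i,b_i)\in\widehat H\times\widehat H$, there is $h\in H$ such that $D(a_ih,b_i)<\infty$ and $D(a_ih^{-1},b_i)<\infty$ for all $i$.*

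*Proof.* Choose a symmetric probability measure $\mu$ on $H$ with full support. For $E\subset H$ put

$$\nu(E)=\lim_{n\to\omega}\frac1n\sum_{k=1}^n\mu^{*k}(E).$$

Then $\nu$ is a finitely additive probability measure with $\nu(E^{-1})=\nu(E)$. It also satisfies

$$\nu(E)=\sum_{s\in H}\mu(s)\,\nu(s^{-1}E).\tag{6}$$

Indeed, the $n$-th average satisfies (6) up to an error of at most $1/n$, and the series converges uniformly in $n$.

A *subspace* is a set of the form

$$A^\perp=\{b\in\widehat H:D(a,b)=\infty\text{ for all }a\in A\},\qquad\emptyset\ne A\subset\widehat H.$$

The intersection of two subspaces is a subspace. By (3), $hA^\perp=(Ah^{-1})^\perp$ for $h\in H$, so $H$ permutes the subspaces.

Consider a chain $A_0^\perp\subsetneq\dots\subsetneq A_k^\perp$. For $1\le i\le k$ choose $y_i\in A_i^\perp\setminus A_{i-1}^\perp$, and then $x_i\in A_{i-1}$ with $D(x_i,y_i)<\infty$. We have $D(x_i,y_j)=\infty$ for $j<i$, so $k\le d$ by Lemma 2.1. We can therefore define the *height* of a subspace as the greatest length of an increasing chain of subspaces ending at it. Height is $H$-invariant and strictly increasing under strict inclusion.

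Fix $b\in\widehat H$, and put $f(W)=\nu\{h\in H:hb\in W\}$. We claim that $f(W)=0$ for every subspace $W$.

Suppose not. Let $e$ be the least height of a subspace on which $f$ is positive, and let $\mathcal W$ be the set of subspaces of height $e$. Two distinct members of $\mathcal W$ meet in a subspace of smaller height, on which $f$ vanishes. By finite additivity, $\sum_{W\in\mathcal W}f(W)\le1$. Hence $f$ attains a positive maximum on $\mathcal W$, and the set $\mathcal W_0$ on which it does so is finite.

By (6), $f(W)=\sum_s\mu(s)f(s^{-1}W)$. As $\mu$ has full support, $\mathcal W_0$ is $H$-invariant. Thus any $W=A^\perp\in\mathcal W_0$ is nonempty and has a stabilizer $K$ of finite index in $H$. For $a\in A$ and $w\in W$, formula (3) gives $D(ak,w)=\infty$ for all $k\in K$. This contradicts irreducibility and proves the claim.

By the claim and (3), each set $E_i=\{h\in H:D(a_ih,b_i)=\infty\}$ is $\nu$-null, and so is $E_i^{-1}$. Finitely many null sets do not cover $H$. ∎

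### 3.4. Free subgroups

For $u,v\in\widehat H$, write $u\preceq v$ if there is a finite constant $C$ such that

$$D(u,x)\le D(v,x)+C\qquad\text{for all }x\in\widehat H.$$

Write $u\prec v$ if $u\preceq v$ and, in addition, for every real $M$ there is $x\in\widehat H$ with

$$D(u,x)<\infty\quad\text{and}\quad D(v,x)>D(u,x)+M.$$

These relations have the following properties.

- **(P1)** The relation $\preceq$ is transitive, and $u\preceq v\prec w$ implies $u\prec w$. This is immediate from the definitions.
- **(P2)** If $D(b,u)<\infty$, then $u\preceq bu$. Indeed, (2) gives $D(u,x)\le D(b,u)+D(bu,x)$.
- **(P3)** If $u\preceq v$ and $\operatorname{len}u=\infty$, then $\operatorname{len}v=\infty$. To see this, take $x=u^{-1}$ and use (1).
- **(P4)** For $h\in H$, we have $u\prec v$ if and only if $uh\prec vh$. This follows from (3).

**Lemma 3.4.** *If $u_1\prec u_2\prec\dots\prec u_k$ in $\widehat H$, then $k\le d$.*

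*Proof.* Choose $C\ge0$ such that $D(u_i,x)\le D(u_j,x)+C$ for all $i\le j$ and all $x$. Put $x_k=1$ and $e_k=0$. For $j=k-1,\dots,1$ in turn, choose $x_j\in\widehat H$ such that

$$e_j:=D(u_j,x_j)<\infty,\qquad D(u_{j+1},x_j)>e_j+(C+e_{j+1}+\dots+e_k).$$

Then $D(u_i,x_j)>e_j+\dots+e_k$ whenever $i>j$.

Let $\sigma\ne\mathrm{id}$, and let $j$ be the least index that it moves. Then $\sigma(j)>j$. Since $D\ge0$,

$$\sum_iD(u_{\sigma(i)},x_i)\ge e_1+\dots+e_{j-1}+D(u_{\sigma(j)},x_j)>\sum_iD(u_i,x_i).$$

Lemma 2.1 gives $k\le d$. ∎

Call $u\in\widehat H$ *terminal* if $\operatorname{len}u=\infty$ and there is no $v\in\widehat H$ with $u\prec v$.

**Lemma 3.5.** *Suppose that $\operatorname{len}$ is unbounded on $H$. Then terminal elements exist, and every terminal element $u$ has the following properties.*

1. *If $b\in\widehat H$ and $D(b,u)<\infty$, then $bu$ is terminal.*
2. *For all $h,h'\in H$, the element $huh'$ is terminal.*
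3. *If $b\in\widehat H$ and $D(b,u)<\infty$, then*
$$\sup\{D(b,ux):x\in\widehat H,\ D(u,x)<\infty\}<\infty.$$

*Proof.* Some element of $\widehat H$ has infinite $\operatorname{len}$. Starting from it, extend a $\prec$-chain for as long as possible. The process stops by Lemma 3.4, and the last element is terminal by (P3).

Part 1 follows from (P1)–(P3).

For part 2, the element $hu$ is terminal by part 1 and (1). Right multiplication by $h'$ preserves terminality, by (P4) and the subadditivity of $\operatorname{len}$.

For part 3, we have $u\preceq bu$ but not $u\prec bu$. So there is $M$ such that $D(bu,x)\le D(u,x)+M$ whenever $D(u,x)<\infty$. For such $x$, formula (2) gives

$$D(b,ux)=D(b,u)+D(bu,x)-D(u,x)\le D(b,u)+M.\qquad∎$$

The bound in part 3 does not depend on the size of $D(u,x)$. This is what prevents cancellation from accumulating along a long word.

**Proposition 3.6.** *If $\ell$ is irreducible and $\operatorname{len}$ is unbounded on $H$, then conclusion (a) of Theorem E holds.*

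*Proof.* Let $u$ be terminal. We apply Proposition 3.3 three times.

First, choose $f\in H$ with $D(u^{-1}f^{\pm1},u)<\infty$, and put $v=u^{-1}fu$. By Lemma 3.5(1), both $v$ and $v^{-1}$ are terminal.

Second, choose $h\in H$ with $D(vh,v)<\infty$ and $D(v^{-1}h^{-1},v^{-1})<\infty$, and put $s=vh$. By (3), both $D(s,s)$ and $D(s^{-1},s^{-1})$ are finite.

Third, choose $k\in H$ with $D(s^\epsilon k^{\pm1},s^\eta)<\infty$ for all $\epsilon,\eta\in\{1,-1\}$, and put $t=ksk^{-1}$.

By Lemma 3.5(2), the elements $s^{\pm1}$ and $t^{\pm1}$ are all terminal. Regard them as four formal letters, and call a pair of letters $(p,q)$ *admissible* if the word $pq$ is reduced. By our choices and (3), $D(p,q)<\infty$ for every admissible pair. Lemma 3.5(3) now gives one finite constant $C>0$ such that

$$D(q,x)<\infty\ \Longrightarrow\ D(p,qx)<C\tag{7}$$

for all admissible $(p,q)$ and all $x\in\widehat H$.

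We claim that for $\omega$-almost every $n$,

$$D(q_n,x)\le C\ \Longrightarrow\ D(p_n,q_nx)\le C\tag{8}$$

for all admissible $(p,q)$ and all $x\in H$. Otherwise, as there are finitely many pairs, one fixed pair has a counterexample $x_n$ for $\omega$-almost every $n$. Put $x_n=1$ for the other $n$. The sequence $x=(x_n)$ then satisfies $D(q,x)\le C$ and $D(p,qx)\ge C$, contrary to (7).

Fix $n$ such that (8) holds and both $\operatorname{len}s_n$ and $\operatorname{len}t_n$ are at least $2C+1$. Let $w=g_N\cdots g_1$ be a reduced word in the letters $s_n^{\pm1},t_n^{\pm1}$. Starting from $D(g_1,1)=0$ and applying (8) repeatedly, we get $D(g_i,g_{i-1}\cdots g_1)\le C$ for all $i$. Hence

$$\ell(w)\ge\sum_{i=1}^N(\ell(g_i)-C).$$

Adding the same inequality for $w^{-1}$ gives

$$\operatorname{len}w\ge\sum_{i=1}^N(\operatorname{len}g_i-2C)\ge N.$$

In particular $w\ne1$ when $N\ge1$. So $s_n$ and $t_n$ freely generate a subgroup with the required property. ∎

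### 3.5. Conclusion of the proof

We argue by induction on $d$.

If $\operatorname{len}$ is bounded, Proposition 3.1 gives (b) with $K=H$ and $r=1$. If $\operatorname{len}$ is unbounded and $\ell$ is irreducible, Proposition 3.6 gives (a).

In the remaining case $\ell$ is reducible. The gauges $\ell_1,\ell_2$ of Proposition 3.2 have positive ranks whose sum is at most $d$. So this case does not occur when $d=1$, and for $d>1$ the induction hypothesis applies to both gauges.

If (a) holds for $\ell_1$ or $\ell_2$, then it holds for $\ell$, because $\ell_i\le\ell$. Otherwise (b) holds for both. Intersect the two finite-index subgroups and combine the two lists of homomorphisms. By Proposition 3.2, this gives (b) for $\ell$. Theorem E is proved. ∎

## 4. Garside lattices

Let $L$ be a Garside lattice of height at most $d$. The minimum that defines $\delta$ exists, because $y\le x+k$ and $x\le y+l$ together force $k+l\ge0$. The function $\delta$ satisfies the triangle inequality, and

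$$\delta(x,x)=0,\qquad\delta(x+i,y+j)=\delta(x,y)+j-i,$$

$$\delta(x,y\vee y')=\max(\delta(x,y),\delta(x,y')).$$

Moreover, $\delta(x,y)\le k$ if and only if $y\le x+k$.

**Lemma 4.1.** *If $x_1,\dots,x_k,y_1,\dots,y_k\in L$ and the matrix $a_{ij}=\delta(x_i,y_j)$ is dominant, then $k\le d$.*

*Proof.* In the complete directed graph on $\{1,\dots,k\}$ without loops, give the edge $i\to j$ the weight $a_{ij}-a_{ii}$. By dominance, every directed cycle has negative weight. So there is a greatest weight $c_i\in\mathbb Z$ among the directed walks starting at $i$, the trivial walk included. These numbers satisfy $c_i\ge a_{ij}-a_{ii}+c_j$.

Replace $y_j$ by $y_j+c_j$ and $x_i$ by $x_i+a_{ii}+c_i$. The matrix remains dominant, and now $a_{ii}=0$ and $a_{ij}\le0$ for all $i,j$.

By dominance, the edges $i\to j$ with $a_{ij}=0$ form no directed cycle. After renumbering rows and columns simultaneously, we may therefore assume that $a_{ij}\le-1$ for $j<i$. Thus

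$$y_j\le x_i\ \text{ for all }i,j,\qquad y_j\le x_i-1\ \text{ for }j<i,\qquad y_i\not\le x_i-1.$$

Put $y=y_1\vee\dots\vee y_k$ and

$$p_i=(y-1)\vee y_1\vee\dots\vee y_i\qquad(0\le i\le k).$$

Then $p_{i-1}\le x_i-1$, while $p_i\not\le x_i-1$. So $p_0<\dots<p_k$ is a chain in $[y-1,y]$, and $k\le d$. ∎

Now let a group $H$ act on $L$, fix $o\in L$, and put

$$\ell(g)=\delta(o,go).$$

This is a gauge. Since $\ell(gh)=\delta(g^{-1}o,ho)$, Lemma 4.1 shows that $\operatorname{rk}\ell\le d$.

**Lemma 4.2.** *Let $S\subset H$ be finite and nonempty, and let $k\in\mathbb Z$. If $\lambda(S)<k+1/d$, then there is $y\in L$ with $sy\le y+k$ for all $s\in S$. In particular, $\lambda(S)\le k$.*

*Proof.* Choose $\theta$ with $\lambda(S)<\theta<k+1/d$, and then $N\ge1$ such that $\ell\le N\theta$ on $S^N$. For $x\in L$ put

$$f(x)=\max\{\delta(x,wo)-n\theta:\ 0\le n<N,\ w\in S^n\}.$$

For $w\in S^N$ we have $\delta(x,wo)-N\theta\le\delta(x,o)\le f(x)$. So allowing $n=N$ does not change the maximum. It follows that

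$$f(s^{-1}x)\le f(x)+\theta\qquad(s\in S,\ x\in L).\tag{9}$$

Discard redundant terms one at a time, until

$$f(x)=\max_{1\le j\le q}\big(\delta(x,y_j)+c_j\big)$$

and no term can be omitted. For each $i$ there is then a point $x_i$ at which the $i$-th term strictly exceeds all the others. The matrix $(\delta(x_i,y_j))$ is therefore dominant, and $q\le d$ by Lemma 4.1.

The classes of the $c_j$ cut the circle $\mathbb R/\mathbb Z$ into at most $d$ arcs, one of which has length at least $1/d$. Adding a constant to $f$ preserves (9). So we may assume that every $c_j$, and hence every value of $f$, has fractional part in $[0,1-1/d]$.

Put $y=\bigvee_j(y_j+\lfloor c_j\rfloor)$. Then $\delta(x,y)=\lfloor f(x)\rfloor$ for all $x$. In particular $\lfloor f(y)\rfloor=0$, so $f(y)\le1-1/d$. For $s\in S$, inequality (9) gives

$$\delta(y,sy)=\delta(s^{-1}y,y)\le f(s^{-1}y)\le1-1/d+\theta<k+1.$$

Thus $sy\le y+k$. It follows that $\ell(w)\le\delta(o,y)+nk+\delta(y,o)$ for $w\in S^n$, and so $\lambda(S)\le k$. ∎

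For Garside groups of finite type, the next statement is due to Lee and Lee [LL07].

**Corollary 4.3.** *For every $g\in H$, the number $\lambda(g)$ is rational with denominator at most $d$.*

*Proof.* By Lemma 4.2, no number $n\lambda(g)=\lambda(g^n)$ with $n\ge1$ has fractional part in $(0,1/d)$. An irrational number, or a rational number with reduced denominator greater than $d$, has such a multiple. ∎

## 5. Proofs of the main results

### Proof of Theorem D

Apply Theorem E to $\ell(g)=\delta(o,go)$. Its conclusion (a) is conclusion (a) of Theorem D. So assume that Theorem E(b) holds. After shrinking $K$, we may assume that $K$ is normal in $H$. We have

$$\lambda(g)=\max_{1\le i\le r}\chi_i(g),\qquad \lambda(S)=\max_{s\in S}\lambda(s)\tag{10}$$

for all $g\in K$ and all nonempty finite $S\subset K$.

Discard redundant $\chi_i$ until none can be omitted. For each $i$ there is then $g_i\in K$ with $\chi_i(g_i)>\chi_j(g_i)$ for all $j\ne i$. Hence, for every $g\in K$ and all sufficiently large $n$,

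$$\chi_i(g)=\lambda(g_i^ng)-\lambda(g_i^n).\tag{11}$$

By Corollary 4.3, the homomorphism $\chi=d!\,(\chi_1,\dots,\chi_r)$ takes its values in $\mathbb Z^r$.

*Conjugation permutes the $\chi_i$.* Let $h\in H$, and put $\chi'_j(g)=\chi_j(hgh^{-1})$. Since $\lambda$ is conjugation invariant, $\lambda=\max_j\chi'_j$ on $K$. Given $i$, choose $j$ with $\chi'_j(g_i)=\lambda(g_i)$. By (11), for every $g\in K$ and all large $n$,

$$\chi'_j(g)=\chi'_j(g_i^ng)-\lambda(g_i^n)\le\chi_i(g).$$

Replacing $g$ by $g^{-1}$ shows that $\chi'_j=\chi_i$. The $\chi_i$ are distinct, so there is a unique permutation matrix $\pi(h)$ with

$$\chi(hgh^{-1})=\pi(h)\chi(g)\qquad(g\in K).$$

By uniqueness, $\pi:H\to S_r$ is a homomorphism that is trivial on $K$.

*Construction of $\rho$.* Let $T$ be a transversal of $K$ in $H$, and let $\overline x\in T$ represent the coset of $x$. Put

$$\kappa(h,t)=ht\,(\overline{ht})^{-1}\in K,\qquad c(h)=\sum_{t\in T}\chi(\kappa(h,t))\in\mathbb Z^r.$$

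The identity $\kappa(gh,t)=g\kappa(h,t)g^{-1}\cdot\kappa(g,\overline{ht})$ gives $c(gh)=c(g)+\pi(g)c(h)$. So $\rho=(c,\pi)$ is a homomorphism $H\to\mathbb Z\wr S_r$. On $K$ we have $c=[H:K]\,\chi$, and therefore $K\cap\ker\rho=\ker\chi$.

*The kernel.* Let $N\le\ker\rho$ be finitely generated. Its finite-index subgroup $N\cap K$ has a nonempty finite symmetric generating set $S$. By (10), $\lambda(S)=0$. Lemma 4.2 gives $y\in L$ with $sy\le y$ for all $s\in S$. As $S$ is symmetric, $sy=y$ for all $s\in S$. The orbit $Ny$ is therefore finite, and $N$ fixes its join. This proves (b).

*The last assertion.* Its hypothesis says that $\lambda(g)+\lambda(g^{-1})=0$ for all $g\in H$. This rules out (a), because a basis element of $F$ would satisfy $\lambda(g)+\lambda(g^{-1})\ge1$. By (10), it also gives $\max_i\chi_i=\min_i\chi_i$ on $K$. Hence $r=1$. ∎

### Proof of Theorem A

We use three basic facts, valid in both finite and infinite type [DDGKM]. The order $\le$ is a left-invariant lattice order on $G$. Conjugation by $\Delta$ preserves $G^+$. Every element lies between two powers of $\Delta$.

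A chain of length $k$ in $[x,x\Delta]$ yields a factorization of $\Delta$ into at least $k$ nontrivial positive elements. So $L=G$, with $x+1=x\Delta$, is a Garside lattice of height at most $d=\|\Delta\|$. The action by left multiplication is free, and $\delta(1,g)+\delta(g,1)=\operatorname{len}g$.

Suppose that (a) fails for $H$. By Theorem D and freeness, every countable subgroup of $H$ embeds in $\mathbb Z\wr S_d$, and is therefore finitely generated. It follows that $H$ itself is finitely generated. Otherwise it would contain a strictly increasing sequence of finitely generated subgroups, whose union would be countable and not finitely generated. So $H$ is countable, and (b) holds.

The two conclusions are exclusive, because $\mathbb Z\wr S_d$ is virtually abelian.

Finally, if $g$ is periodic, then $\operatorname{len}g^n$ is bounded in $n$. So if every element of $H$ is periodic, (a) fails and $H$ is countable. The last assertion of Theorem D then embeds $H$ in $\mathbb Z\wr S_1=\mathbb Z$. ∎

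### Proof of Corollary B

Let $Q\le G_\Delta$, and let $H\le G$ be its preimage.

*Part 1.* If $Q$ is a torsion group, every element of $H$ is periodic. By Theorem A, $H$ is cyclic. It contains $\Delta^m$, so it has a generator $h$ with $h^n=\Delta^m$ for some $n\ge1$. Thus $Q$ is cyclic of order $n$. For the gauge $\sup$ we have $\lambda(h)=m/n>0$. Corollary 4.3 gives $m/n\ge1/d$, that is, $n\le md$.

*Part 2.* The function $\operatorname{len}$ is constant on cosets of $\langle\Delta^m\rangle$. It descends to a subadditive function on $G_\Delta$, which is bounded above by a constant multiple of word length. In case (a) of Theorem A, the inequality $\operatorname{len}w\ge|w|$ therefore shows that $F$ maps injectively onto an undistorted subgroup of $G_\Delta$.

In case (b), $H$ has a free abelian subgroup $A$ of rank at most $d$ and index at most $d!$. The group $A\cap\langle\Delta^m\rangle$ is infinite, so the image of $A$ in $Q$ has torsion-free rank at most $d-1$. ∎

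### Proof of Corollary C

*Part 1.* McCammond and Sulway [MS, Theorems A–C] embed every irreducible Euclidean Artin group in a Garside group of infinite type. Their Garside monoids carry an additive weight that is bounded away from zero on the generators, so $\|a\|<\infty$ for every positive element $a$. Finite direct products of Garside groups are Garside. Hence Theorem A applies.

*Part 2.* This is immediate from Theorem A. Haettel and Huang [HH2] prove that $\Gamma\times\mathbb Z$ is Garside when $\Gamma$ is an Artin group of cyclic type. This means that its Dynkin diagram is a cycle with finite labels and that all its proper parabolic subgroups are spherical.

*Part 3.* A weak Garside group is the group of loops at an object of a Garside groupoid. It acts freely on the Garside lattice of morphisms starting at that object [Bs, HH1]. In finite type, this lattice has finite height and the group is countable. Hence Theorem D applies to each subgroup, and in case (b) the kernel is trivial. ∎

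### Sharpness

The group $\mathbb Z^d$ with $\Delta=(1,\dots,1)$ attains the rank bounds in Theorem A and Corollary B. The group $\langle x\rangle\cong\mathbb Z$ with $\Delta=x^d$ attains the order bound in Corollary B.

For free actions, Theorem D gives a complete classification. A group acting freely on a lattice is torsion-free, because a finite subgroup fixes the join of any of its orbits. Conversely, every torsion-free subgroup of $\mathbb Z\wr S_d$ acts freely on the Garside lattice $\mathbb Z^d$, since point stabilizers in $\mathbb Z\wr S_d$ are finite. Thus a countable group without nonabelian free subgroups acts freely on a Garside lattice of height at most $d$ if and only if it is isomorphic to a torsion-free subgroup of $\mathbb Z\wr S_d$.
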